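\documentclass[a4paper,12pt]{amsart}
\usepackage[totalwidth=15.75cm,totalheight=22.3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PS}{\mathcal{P}}
\newcommand{\s}{\underline{s}}
\newcommand{\cc}{\underline{c}}
\newcommand{\rr}{\underline{r}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Cremer points can be endpoints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37F10 (primary), 37F20, 37F50, 30D05 (secondary)}

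\begin{abstract}
We study the non-escaping endpoints of exponential maps $f_a(z)=e^z+a$ whose singular value belongs to the Julia set. We show that a Cremer fixed point can be an endpoint. Indeed, if the partial quotients of its rotation number grow sufficiently quickly, then uncountably many hairs land at this point. For the same maps, the singular value $a$ is neither on a hair nor an endpoint, which answers a question of Rempe.

The proof applies equally to quadratic polynomials. It gives a positive answer to Milnor's question whether an external ray can land at a Cremer point, and yields Julia sets that fall into uncountably many components when the Cremer point is removed.
\end{abstract}
\maketitle

\section{Introduction}

Much of what is known about the Julia set $J(f_a)$ of an exponential map
\[ f_a\colon\C\to\C;\quad z\mapsto e^z+a \]
comes from the curves contained in its escaping set $I(f_a)=\{z\colon f_a^n(z)\to\infty\}$. These curves are called \emph{hairs} or \emph{rays}, and their landing points are called \emph{endpoints}; see \cite{SZ03a,AR17}. If the singular value $a$ lies in the Fatou set, then all non-escaping points of $J(f_a)$ are endpoints. Evdoridou and Rempe-Gillen \cite{ER18} proved that in this case these points, together with infinity, form a totally separated set.

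If $a\in J(f_a)$, then some non-escaping points of the Julia set are not endpoints \cite[Proposition~2.4]{ER18}, and it becomes a basic problem to decide which ones are. The first points to consider are the periodic points and the singular value.

Parabolic points are always endpoints \cite{SZ03b}. So are repelling periodic points when the singular orbit is bounded \cite{BL14}; see \cite{Rem06} for unbounded orbits. The remaining periodic points in the Julia set are the \emph{Cremer points}: irrationally indifferent periodic points near which the map is not linearisable. By the snail lemma, no periodic ray lands at such a point, but this says nothing about other rays. Milnor \cite{Mil92} asked, in the setting of quadratic polynomials, whether any ray can land at a Cremer point. To our knowledge this has remained open in both families. We show that the answer is positive in both.

For $\theta\in(0,1)$, set
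\[ a(\theta)=2\pi i\theta-e^{2\pi i\theta}\qquad\text{and}\qquad E_\theta=f_{a(\theta)}. \]
Then $2\pi i\theta$ is a fixed point of $E_\theta$ with multiplier $e^{2\pi i\theta}$. Rays are labelled by sequences of integers, called \emph{addresses}, and we are interested in the following ones.

\begin{dfn}[Rotation addresses]
For $\theta\in(0,1)$ and $x\in\R/\Z$, let $\s(\theta,x)=s_0s_1s_2\dots$ be the sequence of zeros and ones given by
\[ s_k=\lfloor (k+1)\theta+x\rfloor-\lfloor k\theta+x\rfloor . \]
\end{dfn}

When $\theta$ is irrational, different $x$ give different addresses. In this case we write $\theta=[0;A_1,A_2,\dots]$ for its continued fraction expansion, and $p_n/q_n$ for the convergents.

\begin{theorem}[Cremer points can be endpoints]\label{thm:main}
There is a function $N\colon\N\to\N$ with the following property. Suppose that $\theta\in(0,1)$ is irrational and
\begin{equation}\label{eqn:growth}
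A_{n+1}\geq N(q_n)\quad\text{for all sufficiently large $n$}.
\end{equation}
Then $2\pi i\theta$ is a Cremer point of $E_\theta$. For Lebesgue-almost every $x$, the ray with address $\s(\theta,x)$ lands at this point.
\end{theorem}

The numbers satisfying~\eqref{eqn:growth} form a dense and uncountable subset of $(0,1)$. Our proof gives no explicit bound for $N$, and we do not decide whether \emph{every} Cremer point is an endpoint.

\subsection*{Accessibility of the singular value}
A singular value $a\in J(f_a)$ is called \emph{accessible} if it is on a hair or an endpoint. This hypothesis underlies results on non-landing rays \cite{Rem07}, on connected escaping sets \cite{Rem11} and on the topology of non-escaping points \cite[Section~4]{ER18}. Rempe \cite[Section~1]{Rem11} raised the question whether it always holds. It does not.

\begin{theorem}[Inaccessible singular values]\label{thm:singular}
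The function $N$ can be chosen such that, whenever $\theta$ satisfies~\eqref{eqn:growth}, the singular value of $E_\theta$ belongs to the Julia set but is neither on a hair nor an endpoint.
\end{theorem}

For polynomials, Kiwi \cite{Kiw00} showed that a Cremer point that is approximated by small cycles forces the existence of an inaccessible critical point.

\subsection*{Quadratic polynomials}
Consider $P_\theta(z)=e^{2\pi i\theta}z+z^2$, and identify a sequence of zeros and ones with the external angle that has this binary expansion.

\begin{theorem}[External rays landing at Cremer points]\label{thm:quadratic}
The function $N$ can be chosen such that, whenever $\theta$ satisfies~\eqref{eqn:growth}, the origin is a Cremer point of $P_\theta$, and the external ray at angle $\s(\theta,x)$ lands there for almost every $x$. Moreover, $J(P_\theta)\setminus\{0\}$ has uncountably many connected components.
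\end{theorem}

Schleicher and Zakeri \cite{SZa00} proved that, for a quadratic polynomial with a Cremer fixed point, any point at which two rays land is eventually mapped to the Cremer point. Theorem~\ref{thm:quadratic} shows that such points can exist. Much is now known about the postcritical sets of the maps $P_\theta$ through renormalisation; see \cite{Che17,DL22,DL26}. We do not use these results.

\subsection*{Parabolic perturbations}
We obtain our maps by repeatedly perturbing a parabolic fixed point. This strategy was used by S{\o}rensen \cite{Sor98}, following ideas of Douady, to construct a ray that accumulates at a Cremer point and does not land. Limits of rays under parabolic perturbation have also been studied in \cite{Lav89,Kap21,PZ}.

The main new step is to show that, for suitable perturbations, very few rays behave discontinuously. If we pass from $[0;A_1,\dots,A_n]$ to $[0;A_1,\dots,A_n,A]$, then the number of rays in the cycle landing at the fixed point tends to infinity with $A$. We prove that all but a bounded number of these rays stay close, \emph{along their entire length}, to rays of the unperturbed map. To do so, we follow the rays through the horn map of the parabolic point and show that they wind only a bounded amount in the \'Ecalle cylinder.

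\subsection*{Structure of the article}
Section~\ref{sec:prelim} collects what we need about rays and horn maps. The perturbation result is proved in Section~\ref{sec:perturb}. We deduce Theorems~\ref{thm:main} and~\ref{thm:singular} in Section~\ref{sec:exp}, and Theorem~\ref{thm:quadratic} in Section~\ref{sec:quad}.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation and background}
In this section and the next, $(g_\theta)_{\theta\in(0,1)}$ is either of the families $(E_\theta)$ and $(P_\theta)$, and $\alpha(\theta)$ is the indifferent fixed point, $2\pi i\theta$ or $0$ respectively. The map $g_\theta$ has one finite singular value, and is a covering over the complement of this value. Parabolic points, Cremer points and boundary points of Siegel discs are all accumulation points of the singular orbit, so the singular value does not escape. For such classical facts, see \cite{Ber93,Mil06}.

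We say that compact paths $c_A$ \emph{converge} to a path $c$ if they do so uniformly after reparametrisation. The following consequence of the inverse function theorem will be called the \emph{lifting principle}. Suppose that $\varphi_A\to\varphi$ locally uniformly, where these maps are holomorphic, and that $c_A\to c$. Suppose also that $c=\varphi\circ\tilde c$, where $\varphi'\neq0$ along $\tilde c$. Then, for large $A$, the path $c_A$ has a unique lift under $\varphi_A$ that starts near the initial point of $\tilde c$, and these lifts converge to $\tilde c$.

\subsection*{Rays}
Let $\s$ be a sequence of zeros and ones or, in the exponential case, any bounded sequence of integers. The ray of $g_\theta$ with address $\s$ is an injective curve $R^\theta_{\s}\colon\R\to I(g_\theta)$. We parametrise it so that it tends to infinity as $t\to-\infty$ and
\[ g_\theta\bigl(R^\theta_{\s}(t+1)\bigr)=R^\theta_{\sigma\s}(t), \]
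where $\sigma$ is the shift. For $P_\theta$, the point $R^\theta_{\s}(t)$ has potential $2^{-t}$. For $E_\theta$ we use the rays of \cite{SZ03a}, with a fixed change of parameter; here
\[ \re R^\theta_{\s}(t)\to+\infty\quad\text{and}\quad\im R^\theta_{\s}(t)\to2\pi s_0\qquad\text{as $t\to-\infty$.} \]
A ray \emph{lands} if it has a finite limit as $t\to+\infty$. Rays with different addresses are disjoint, and their anticlockwise order at infinity is the lexicographic order of the addresses. (For $P_\theta$, the two expansions of a dyadic angle are an exception, which will not concern us.)

The point $R^\theta_{\s}(t)$ depends continuously on $(\theta,\s,t)\in(0,1)\times\{0,1\}^{\N_0}\times\R$. For very negative $t$ this follows from the construction of the rays as uniform limits. It extends to all $t$ by the lifting principle, since no ray contains the singular value.

We abbreviate $R^\theta_x=R^\theta_{\s(\theta,x)}$. Note that $\sigma\s(\theta,x)=\s(\theta,x+\theta)$, and that $\s(\theta,x)$ is non-decreasing in $x\in[0,1)$. All fractions are in lowest terms. The addresses $\s(p/q,x)$ form a cycle $\Sigma_{p/q}$ of exact period $q$, and each of them corresponds to an interval of values of $x$ of length $1/q$. The next lemma is well known for quadratic polynomials \cite{BS94}; we include a proof that covers both families.

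\begin{lemma}[Rays at parabolic points]\label{lem:parabolic}
Let $\theta=p/q\in(0,1)$. Then every ray of $g_\theta$ with address in $\Sigma_{p/q}$ lands at $\alpha(\theta)$.
\end{lemma}
\begin{proof}
Some cycle of periodic rays lands at $\alpha=\alpha(\theta)$, by \cite[Theorem~18.11]{Mil06} and \cite[Theorem~5.4]{SZ03b}. The map $g_\theta$ preserves their cyclic order at $\alpha$ and rotates the repelling directions by $p/q$ of a turn. So the cycle consists of $q$ rays, and their addresses $\s^0<\dots<\s^{q-1}$ satisfy $\sigma\s^i=\s^{i+p\bmod q}$. The shift reverses the order of $\s^{q-p-1}$ and $\s^{q-p}$, which therefore have different first entries. If all entries belong to $\{0,1\}$, it follows that $\s^i$ begins with $0$ exactly when $i<q-p$. Hence $\s^i=\s(p/q,i/q)$, as required.

It remains to show that only $0$ and $1$ occur in the exponential case. Two rays of the cycle, together with $\alpha$, form a curve that is disjoint from its translate by $2\pi i$. So the first entries of their addresses differ by at most one; otherwise the ends of the two curves would alternate at infinity. Thus the entries take exactly two consecutive values.

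Observe that $0<\im a(\theta)<2\pi$, and that the preimage of the half-plane $\{\im z>\im a(\theta)\}$ consists of the strips $\{2\pi k<\im z<2\pi k+\pi\}$. Suppose that all entries are at least $1$. Then the rays of the cycle lie in this half-plane for very negative $t$. If they do so for $t\leq T$, then for $t\leq T+1$ each of them lies in the strip whose index is its first entry, and hence again in the half-plane. So the rays lie entirely in $\{\im z>2\pi\}$ and cannot land at $\alpha$. In the same way, the entries cannot all be at most $0$.
\end{proof}

\subsection*{Horn maps}
From now until the end of Section~\ref{sec:perturb}, fix $p/q\in(0,1)$ and a fraction $p'/q'$ with $1\leq q'<q$ and $|p'q-pq'|=1$. For $A\in\N$, set
\[ Q=Q(A)=Aq+q'\qquad\text{and}\qquad\theta_A=\frac{Ap+p'}{Q}. \]
We write $g=g_{p/q}$, $g_A=g_{\theta_A}$, $F=g^q$, $F_A=g_A^q$ and $\alpha=\alpha(p/q)$. We assume that $p'/q'>p/q$. In the other case, upper and lower half-planes are interchanged in what follows, and $e^{2\pi iw}$ is replaced by $e^{-2\pi iw}$.

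The singular orbit of $g$ converges to $\alpha$; let $\PS$ be its closure. As there is only one singular value, $F$ has exactly $q$ attracting and $q$ repelling directions at $\alpha$. Fix a repelling direction, and let $\Psi$ be an associated inverse Fatou coordinate. Thus $\Psi$ is entire, maps a left half-plane conformally onto a repelling petal, and satisfies $\Psi(w+1)=F(\Psi(w))$.

The function $\Psi$ maps some upper and some lower half-plane into the basins, under $F$, of the two adjacent attracting directions. These directions are different, as $q\geq2$. Let $B$ be the basin of the attracting direction that contains $g^{q'}(\Psi(w))$ for large $\im w$. Let $\Phi\colon B\to\C$ be a Fatou coordinate, so $\Phi\circ F=\Phi+1$. Let $\chi$ be the branch of $\Phi^{-1}$ that maps a right half-plane onto an attracting petal. The \emph{horn map} is
\[ H=\Phi\circ g^{q'}\circ\Psi\colon W\to\C,\qquad\text{where}\quad W=\{w\colon g^{q'}(\Psi(w))\in B\}. \]
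It commutes with translation by $1$, and we normalise $\Phi$ so that $H(w)-w\to0$ as $\im w\to+\infty$.

The open set $W$ contains an upper half-plane and omits a lower half-plane. Hence, in the coordinate $\zeta=e^{2\pi iw}$, the horn map becomes a holomorphic map $h$ on a \emph{bounded} open neighbourhood of $0$, with $h(0)=0$ and $h'(0)=1$.

We use the theory of parabolic implosion, due to Douady, Lavaurs and Shishikura, in the following form.

\begin{proposition}[Perturbed Fatou coordinates]\label{prop:implosion}
There are $\xi,\eta>0$ and, for all large $A$, holomorphic functions $\Psi_A$ on $\{\re w>\xi-A\}$ and $H_A$ on $\{\im w>\eta\}$ with the following properties.
\begin{enumerate}[(a)]
\item $\Psi_A(w+1)=F_A(\Psi_A(w))$.
\item As $A\to\infty$, we have $\Psi_A\to\Psi$ locally uniformly in $\C$, and $\Psi_A(w-A)\to\chi(w)$ locally uniformly in $\{\re w>\xi\}$.\label{item:conv}
\item For every $\varepsilon>0$ there is $L$ such that, for all large $A$, we have $|\Psi_A(w)-\alpha|<\varepsilon$ whenever $L-A\leq\re w\leq-L$.\label{item:small}
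\item $H_A$ commutes with translation by $1$, and $H_A(w)-w\to0$ as $\im w\to+\infty$. Furthermore, $H_A\to H$ uniformly, and
\begin{equation}\label{eqn:return}
\Psi_A\circ H_A=g_A^Q\circ\Psi_A
\end{equation}
wherever both sides are defined.\label{item:return}
\end{enumerate}
\end{proposition}

See \cite[Sections~4 and~7, and the Appendix]{Shi98}, and also \cite{Shi00,Oud02}. Let us explain the normalisation. The map $F_A$ has multiplier $e^{2\pi i/Q}$ at $\alpha(\theta_A)$, and $\Psi_A$ is the inverse Fatou coordinate for the gate that leads from the petal in $B$ to our repelling petal, extended to the right by (a). The map $g_A^{q'}$ takes the neighbouring gate to this one, and $H_A$ is the resulting transition map near the end that corresponds to $\alpha(\theta_A)$. In general, these transition maps and the maps $\Psi_A(\cdot-A)$ converge only after they are corrected by one and the same translation, the \emph{phase}. In our case $(g_A^Q)'(\alpha(\theta_A))=1$, so the phase is zero.

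Maps $H_A\to H$ satisfying~\eqref{eqn:return} also exist near any compact subset of $W$. Indeed, fix a large $n$. By~\ref{item:conv}, for large $A$ we can define $H_A(w)$, close to $H(w)$, by
\[ \Psi_A(H_A(w)+n-A)=g_A^{q'}(\Psi_A(w+n)). \]
Applying $F_A^{A-n}$ to both sides gives~\eqref{eqn:return}.

The following properties are standard for rational maps; compare \cite{BE02,Shi00}. We check that they also hold in our setting.

\begin{lemma}[Covering properties]\label{lem:covering}
The map $\Psi$ is a covering over $\C\setminus\PS$. There is $\nu\in\C$ such that $\Phi(\PS\cap B)\subset\nu+\Z$, and $H$ is a covering over $\C\setminus(\nu+\Z)$. The orbit of $\omega=e^{2\pi i\nu}$ under $h$ is defined for all time and tends to $0$. Finally, $h''(0)\neq0$.
\end{lemma}
\begin{proof}
Let $U$ be a disc whose closure avoids $\PS$, and let $\Psi(w)\in U$. On a slightly larger disc, consider the branches $\varphi_n$ of $F^{-n}$ that take $\Psi(w)$ to $\Psi(w-n)$. They omit $\PS$, and tend to $\alpha\in\PS$ at one point. By the theorems of Montel and Hurwitz, they tend to $\alpha$ uniformly on $\overline U$. So $\varphi_n(\overline U)$ eventually lies in the repelling petal, where $\Psi$ is invertible. This gives a branch of $\Psi^{-1}$ on $U$ that takes $\Psi(w)$ to $w$, and proves the first claim.

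The set $\PS\cap B$ is a single orbit of $F$, so $\nu$ exists. Let $U$ be a disc that avoids $\nu+\Z$. For large $n$, the domain $\chi(U+n)$ is simply connected and avoids $\PS$. The set $H^{-1}(U)$ is the increasing union of the sets $\{w\colon g^{q'}(\Psi(w+n))\in\chi(U+n)\}$. By the first claim, $H$ maps each component of each of these sets conformally onto $U$. So $H$ is a covering over $\C\setminus(\nu+\Z)$, and $h$ is a covering over $\C\setminus\{0,\omega\}$.

In particular, since its domain is bounded, $h$ is not the identity near $0$. Consider an inverse Fatou coordinate for an attracting direction of $h$ at $0$. It is univalent on a right half-plane and omits $0$. As long as its image omits $\omega$, we can extend it univalently by one unit to the left, using a branch of $h^{-1}$. This process must stop, because no univalent entire function omits $0$. So the orbit of $\omega$ tends to $0$ in this direction. Hence there is only one attracting direction, which means that $h''(0)\neq0$.
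\end{proof}

Let $X$ be the complement in $\C$ of the compact countable set $\{0,\omega,h(\omega),h^2(\omega),\dots\}$. Then $h^{-1}(X)\subset X$, and $h$ is a covering over $X$. The usual proof that periodic rays land gives the following.

\begin{lemma}[Invariant curves of the horn map]\label{lem:landing}
Let $\Gamma\colon[0,\infty)\to X$ be a curve with $h(\Gamma(s+1))=\Gamma(s)$ for all $s\geq0$. Then, as $s\to\infty$, the curve converges either to $0$ or to a repelling fixed point of $h$.
\end{lemma}
\begin{proof}
Let $\Pi\colon\D\to X$ be a universal covering, and let $\hat\Gamma$ be a lift of $\Gamma$. There is a holomorphic map $G\colon\D\to\D$ with $h\circ\Pi\circ G=\Pi$ and $G(\hat\Gamma(s))=\hat\Gamma(s+1)$. The image of $\Pi\circ G$ is bounded, and therefore omits some point $\zeta_0\in X$. Comparing the hyperbolic metrics of $X$ and $X\setminus\{\zeta_0\}$, we see that $G$ contracts the hyperbolic metric by a definite factor wherever $\Pi\circ G$ takes values in a given compact subset of $X$.

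Set $z_n=\hat\Gamma(n)$. The hyperbolic distances $d_n$ from $z_n$ to $z_{n+1}$ are non-increasing. Suppose first that $\Gamma(n)$ belongs to some compact subset of $X$ for infinitely many $n$. For these $n$, the map $G$ contracts the ball of radius $d_0+1$ about $z_n$ by a fixed factor $\kappa<1$. Hence $d_n\to0$, and for some such $n$ we have $d_n<1-\kappa$. Then $G$ maps the closed unit ball about $z_n$ into itself. So $G$ has an attracting fixed point, which attracts all of $\D$ locally uniformly. Its projection is a repelling fixed point of $h$, and $\Gamma$ converges to it.

Otherwise, $\Gamma(n)$ leaves every compact subset of $X$. So does $\Gamma(s)$, since the sets $\hat\Gamma([n,n+1])$ have bounded hyperbolic diameter. The accumulation set of $\Gamma$ is then a bounded connected subset of $\C\setminus X$, and hence a single point. This point is fixed by $h$, so it is $0$.
\end{proof}

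\section{Perturbing a parabolic point}\label{sec:perturb}

All our results are consequences of the following theorem.

\begin{theorem}[Most rays are stable]\label{thm:stable}
As $A\to\infty$, the function
\[ x\mapsto\sup_{t\geq0}\bigl|R^{\theta_A}_x(t)-R^{p/q}_x(t)\bigr| \]
tends to zero in Lebesgue measure on $\R/\Z$.
\end{theorem}
\begin{proof}
Let $u$ be the word formed by the first $q$ entries of $\s(p/q,0)$. Define the word $v$, of length $q'$, by the same formula for $p'/q'$. These are the Christoffel words of the two fractions. The Christoffel word of the mediant of two Farey neighbours is the concatenation of their words \cite[Part~I]{BLRS09}. Hence $\Sigma_{p/q}$ consists of the shifts of $u^\infty$, and $\Sigma_{\theta_A}$ consists of the shifts of $(vu^A)^\infty$.

Let $\gamma$ be the ray of $g$ with address $u^\infty$. By Lemma~\ref{lem:parabolic} it lands at $\alpha$, necessarily in a repelling direction, and we use this direction to define $\Psi$. So there is a curve $\tilde\gamma\colon\R\to\C$ with
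\[ \Psi\circ\tilde\gamma=\gamma\qquad\text{and}\qquad\tilde\gamma(t+q)=\tilde\gamma(t)-1. \]
By Lemma~\ref{lem:covering}, $\Psi'\neq0$ along $\tilde\gamma$. We shall lift one ray of $g_A$ under $\Psi_A$, and show that the tail of the lift has bounded real part. Throughout, $A$ is large, and the constants in $O(1)$ are independent of $A$, $j$ and $t$.

\smallskip
\noindent\emph{Step 1: a common lift.}
Choose $\delta\in(0,1)$ such that $\Psi$ is injective on the disc of radius $2\delta$ about each point of $\tilde\gamma([0,q])$. Then $\Psi_A$ is injective on the concentric discs of radius $\delta$. By the continuity of rays, there is $k\geq1$ with the following property for all large $A$. If the address of a ray of $g_A$ begins with $u^k$, then the restriction of this ray to $[0,q]$ has a lift under $\Psi_A$ that is pointwise within $\delta$ of $\tilde\gamma$. We choose $k$ so that the same holds for $g$ and $\Psi$.

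For $j\geq0$, let $\rho_{A,j}$ be the ray of $g_A$ with address $u^{k+j}(vu^A)^\infty$, and set $\rho_A=\rho_{A,0}$. Then
\[ F_A^j(\rho_{A,j}(t+jq))=\rho_A(t)\qquad\text{and}\qquad g_A^Q(\rho_A(t+Q))=\rho_A(t). \]
The address of $\rho_{A,j}$ belongs to $\Sigma_{\theta_A}$ when $k+j\leq A$. In particular, $\rho_A$ lands at $\alpha(\theta_A)$.

Let $\lambda_j$ be the lift of $\rho_{A,j}|_{[0,q]}$ just described. The points $\lambda_{j+1}(q)+1$ and $\lambda_j(0)$ are both within $\delta$ of $\tilde\gamma(0)$ and have the same image under $\Psi_A$, so they coincide. Therefore
\[ \tilde\rho_A(t)=\lambda_j(t+jq)+j\qquad(j\geq1,\ -jq\leq t\leq-jq+q) \]
defines a curve on $(-\infty,0]$. It satisfies $\Psi_A\circ\tilde\rho_A=\rho_A$ and $|\tilde\rho_A-\tilde\gamma|<\delta$. In particular,
\begin{equation}\label{eqn:negative}
\re\tilde\rho_A(t)=-t/q+O(1)\qquad(t\leq0).
\end{equation}

Suppose that $\tilde\rho_A$ has been continued, as a lift of $\rho_A$, to an interval that contains $(-\infty,0]$. Then on this interval
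\begin{equation}\label{eqn:translates}
\rho_{A,j}(t+jq)=\Psi_A(\tilde\rho_A(t)-j),
\end{equation}
provided that the curve $\tilde\rho_A-j$ lies in the domain of $\Psi_A$. Indeed, both sides are lifts of $\rho_A$ under $F_A^j$, they agree at $t=-jq$, and $\rho_A$ contains no critical value of $F_A^j$.

Let $\beta$ be the ray of $g$ with address $u^kvu^\infty$. The same construction gives a lift $\tilde\beta$ of $\beta|_{(-\infty,0]}$ under $\Psi$, and $\tilde\rho_A\to\tilde\beta$ locally uniformly on $(-\infty,0]$. Since $\beta$ consists of escaping points, $\tilde\beta$ does not meet $W$. By Lemma~\ref{lem:covering}, it therefore avoids $\nu+\Z$.

\smallskip
\noindent\emph{Step 2: one period of the ray.}
We now continue $\tilde\rho_A$ to $[0,Q]$ and show that this piece converges to a compact path $\Gamma_0$. By~\eqref{eqn:negative}, we can fix an integer $l\geq k$ with $\re\tilde\rho_A+l>\xi+1$ on $(-\infty,0]$. Set $m=lq+q'$, so that $Q-m=(A-l)q$. Comparing addresses, we have
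\begin{equation}\label{eqn:m}
g_A^m(\rho_A(t+m))=\rho_{A,A-l}(t).
\end{equation}

Consider the ray $\rho_{A,A-l}$ on the interval $[-m,Q-m]$, and let $T$ be large. On $[-m,T]$, this ray converges to $\gamma$. On $[T,Q-m-T]$ it lies, for large $A$, in a neighbourhood of $\alpha$ that shrinks to $\alpha$ as $T\to\infty$; this follows from~\eqref{eqn:negative}, \eqref{eqn:translates} and Proposition~\ref{prop:implosion}\ref{item:small}. Finally, by~\eqref{eqn:translates} and Proposition~\ref{prop:implosion}\ref{item:conv},
\[ \rho_{A,A-l}(Q-m+s)=\Psi_A(\tilde\rho_A(s)+l-A)\to\chi(\tilde\beta(s)+l) \]
uniformly for $s\in[-T,0]$. The right-hand side tends to $\alpha$ as $s\to-\infty$. Hence $\rho_{A,A-l}|_{[-m,Q-m]}$ converges to a compact path $c$, which first follows $\gamma$ from $\gamma(-m)$ to $\alpha$, and then follows $\chi(\tilde\beta+l)$ from $\alpha$ to $\chi(\tilde\beta(0)+l)$.

Since $\tilde\beta$ avoids $\nu+\Z$, the path $c$ avoids the singular orbit of $g$. So it has a lift $c'$ under $g^m$ that starts at $\beta(0)$. This lift also avoids the singular orbit, and its first part follows $\beta$ to a landing point $z_*$.

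We claim that $z_*\neq\alpha$. Otherwise, as $g^m$ is injective near $\alpha$, the ray $\beta$ would be the preimage of $\gamma$ in the cycle of $\gamma$. Its address would have period $q$, and so $u^kvu^\infty=u^\infty$. Shifting by $kq+q'$, we would obtain $\sigma^{q'}u^\infty=u^\infty$, which is false because $1\leq q'<q$.

As $c$ passes through $\alpha$ only once, it follows that $c'$ is disjoint from $\PS$. By Lemma~\ref{lem:covering}, it has a lift $\Gamma_0$ under $\Psi$ that starts at $\tilde\beta(0)$. Now use~\eqref{eqn:m} and apply the lifting principle, first to $g_A^m$ and then to $\Psi_A$. We see that $\tilde\rho_A$ continues to $[0,Q]$, and that $\tilde\rho_A|_{[0,Q]}\to\Gamma_0$.

The first part of $\Gamma_0$, up to and including the point over $z_*$, lies outside $W$. At a point $w$ of the second part, we have $F^l(g^{q'}(\Psi(w)))=\chi(\tilde\beta(s)+l)$ for some $s\leq0$. So $w\in W$ and $H(w)=\tilde\beta(s)\notin W$. This has two consequences. First, $H$ maps the terminal point of $\Gamma_0$ to its initial point. Second, no point of $\Gamma_0$ can be iterated indefinitely under $H$, so the projection of $\Gamma_0$ under $w\mapsto e^{2\pi iw}$ lies in $X$.

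\smallskip
\noindent\emph{Step 3: the tail has bounded real part.}
Define $\Gamma_{n+1}$ inductively as the lift of $\Gamma_n$ under $H$ that starts at the terminal point of $\Gamma_n$. These lifts exist by Lemma~\ref{lem:covering}, and project into $X$. Note that $\Psi(\Gamma_n)\cap\PS=\emptyset$ for all $n$. For $n=0$ this was shown above, and for $n\geq1$ it holds because $H(\Gamma_n)$ avoids $\nu+\Z$. Hence $\Psi'\neq0$ along $\Gamma_n$.

We claim that, for each fixed $n$ and all large $A$, the lift $\tilde\rho_A$ continues to $[0,(n+1)Q]$, and that $\tilde\rho_A|_{[nQ,(n+1)Q]}\to\Gamma_n$. Suppose that this holds for some $n$. Let $H_A\to H$ be any holomorphic maps that satisfy~\eqref{eqn:return} near the terminal point of $\Gamma_n$. Then
\begin{equation}\label{eqn:ends}
H_A\bigl(\tilde\rho_A((n+1)Q)\bigr)=\tilde\rho_A(nQ)
\end{equation}
for large $A$, because both sides have the same image under $\Psi_A$ and both tend to the initial point of $\Gamma_n$. By the lifting principle, $\tilde\rho_A|_{[nQ,(n+1)Q]}$ has a lift under $H_A$ that starts at $\tilde\rho_A((n+1)Q)$ and converges to $\Gamma_{n+1}$. By~\eqref{eqn:return}, its image under $\Psi_A$ is a lift of $\rho_A|_{[nQ,(n+1)Q]}$ under $g_A^Q$ starting at $\rho_A((n+1)Q)$. So this image is the next piece of $\rho_A$, and the claim follows by induction.

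By Lemma~\ref{lem:landing}, either the paths $\Gamma_n$ converge to a repelling fixed point $w_\infty\in W$ of $H$, or their projections converge to $0$. Suppose that the former holds. Let $U$ be a small disc about $w_\infty$, with closure in $W$. For large $A$, the map $H_A$ is injective on $U$ and has an inverse branch that maps $U$ into itself. Choose $n$ with $\Gamma_n\subset U$. By~\eqref{eqn:ends}, and arguing as above, we can continue $\tilde\rho_A$ within $U$ for all $t\geq nQ$ by iterating this branch. So the tail of $\rho_A$ lies in $\Psi_A(U)$. But $\Psi(\overline U)$ is a compact subset of the parabolic basin of $g$, and hence $\Psi_A(U)$ stays at a definite distance from $\alpha$. This contradicts the fact that $\rho_A$ lands at $\alpha(\theta_A)$.

So the projections of the $\Gamma_n$ converge to $0$. By Proposition~\ref{prop:implosion}\ref{item:return}, the maps $H_A$ induce maps
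\[ h_A(\zeta)=\zeta+b_A\zeta^2+O(\zeta^3) \]
that converge uniformly to $h$ near $0$. Here $b_A\to b=h''(0)/2$, and $b\neq0$ by Lemma~\ref{lem:covering}. In the coordinate $Z=1/(b\zeta)$, the local inverse of $h_A$ has the form $Z\mapsto Z+b_A/b+O(1/Z)$, uniformly in $A$. Hence, if $M$ is large, the round disc $D=\{\zeta\colon\re(1/(b\zeta))>M\}$ is invariant under the local inverses of $h$ and of $h_A$, for all large $A$. Moreover, $D$ contains the projection of $\Gamma_n$ for all large $n$.

Fix such an $n$, and let $U$ be the component of $\{w\colon e^{2\pi iw}\in D\}$ that contains $\Gamma_n$. Since $0\in\partial D$, the set $U$ lies in a vertical strip of width $1/2$. For large $M$, the branch of $H_A^{-1}$ that is close to the identity maps $U$ into itself. As before, $\tilde\rho_A$ continues within $U$ for all $t\geq nQ$. The earlier pieces converge to the compact paths $\Gamma_0,\dots,\Gamma_{n-1}$. We conclude that, for all large $A$, the lift $\tilde\rho_A$ is defined on all of $\R$, and
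\begin{equation}\label{eqn:positive}
\re\tilde\rho_A(t)=O(1)\qquad(t\geq0).
\end{equation}

\smallskip
\noindent\emph{Step 4: conclusion.}
By~\eqref{eqn:negative} and~\eqref{eqn:positive}, for $j\geq0$ and $t\in\R$ we have
\[ \re\bigl(\tilde\rho_A(t-jq)-j\bigr)=-\min(t/q,j)+O(1). \]
Let $\varepsilon>0$. By~\eqref{eqn:translates} and Proposition~\ref{prop:implosion}\ref{item:small}, there is $C\geq k$ such that, for all large $A$,
\[ |\rho_{A,j}(t)-\alpha|<\varepsilon\qquad\text{whenever $C\leq j\leq A-C$ and $t\geq Cq$}. \]
We may assume that also $|\gamma(t)-\alpha|<\varepsilon$ for $t\geq Cq$. On $[0,Cq]$, the ray $\rho_{A,j}$ is within $\varepsilon$ of $\gamma$ once $j$ and $A$ are large, by continuity. So there is $C'\geq C$ such that, for all large $A$,
\[ \sup_{t\geq0}|\rho_{A,j}(t)-\gamma(t)|\leq2\varepsilon\qquad\text{whenever $C'\leq j\leq A-C'$}. \]

Now apply $g_A^i$ for $0\leq i<q$. Since $\gamma([0,\infty))$ is bounded and $\varepsilon$ was arbitrary, we obtain the following for every $\varepsilon>0$ and all large $A$. Apart from a number of exceptions that is bounded independently of $A$, each of the $Q$ rays with address in $\Sigma_{\theta_A}$ is within $\varepsilon$, on $[0,\infty)$, of a ray of $g$ whose address belongs to $\Sigma_{p/q}$ and has the same first $q$ entries.

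Each exceptional address corresponds to a set of values of $x$ of measure $1/Q$. Furthermore, $\s(\theta_A,x)\to\s(p/q,x)$ whenever $qx\notin\Z$. So the measure of the set of $x$ for which these two addresses differ in their first $q$ entries tends to zero. This proves the theorem.
\end{proof}

\section{Exponential maps with a Cremer point}\label{sec:exp}

For each $q$ there are only finitely many choices of $p/q$ and $p'/q'$. By Theorem~\ref{thm:stable}, we can therefore choose $N(q)$ such that the following holds for all these choices, both families and all $A\geq N(q)$:
\begin{equation}\label{eqn:N}
\sup_{t\geq0}\bigl|R^{\theta_A}_x(t)-R^{p/q}_x(t)\bigr|\leq\frac1q\quad\text{for $x$ outside a set of measure at most $\frac1q$}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Recall that
\[ \frac{p_{n+1}}{q_{n+1}}=\frac{A_{n+1}p_n+p_{n-1}}{A_{n+1}q_n+q_{n-1}}. \]
So, for large $n$, the estimate~\eqref{eqn:N} applies with $p/q=p_n/q_n$ and $\theta_A=p_{n+1}/q_{n+1}$. Since $\sum1/q_n<\infty$, the Borel--Cantelli lemma shows that, for almost every $x$, the rays $R^{p_n/q_n}_x$ converge uniformly on $[0,\infty)$.

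If also $x\notin\Z\theta+\Z$, then $\s(p_n/q_n,x)\to\s(\theta,x)$, and by continuity the limit is $R^\theta_x$. By Lemma~\ref{lem:parabolic}, the ray $R^{p_n/q_n}_x$ lands at $\alpha(p_n/q_n)$. As the convergence is uniform, $R^\theta_x$ lands at $\alpha(\theta)$. In particular, $\alpha(\theta)$ is a limit of escaping points. So it is not the centre of a Siegel disc, and hence is a Cremer point.
\end{proof}

To study the singular value, we consider the address
\[ \cc(\theta)=\s(\theta,\theta). \]
For irrational $\theta$, the definition shows that $\s(\theta,x)$ tends to $0\cc(\theta)$ as $x\searrow0$, and to $1\cc(\theta)$ as $x\nearrow1$. As in \cite{Sor98}, we can arrange that the ray with address $\cc(\theta)$ accumulates at the fixed point.

\begin{lemma}[Accumulation at the fixed point]\label{lem:accumulation}
After increasing $N$ if necessary, the ray $R^\theta_{\cc(\theta)}$ accumulates at $\alpha(\theta)$ whenever $\theta$ satisfies~\eqref{eqn:growth}.
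\end{lemma}
\begin{proof}
As $\theta$ tends to $p/q$ from above or from below, $\cc(\theta)$ tends to $\s(p/q,p/q)$ or to $\s(p/q,(p-1)/q)$, respectively. By Lemma~\ref{lem:parabolic}, both of the corresponding rays of $g_{p/q}$ land at $\alpha(p/q)$. By continuity, there is $t\geq q$ such that
\[ \bigl|R^\theta_{\cc(\theta)}(t)-\alpha(\theta)\bigr|<1/q \]
for all $\theta$ sufficiently close to $p/q$. Increase $N(q)$ so that this holds, for each $p$, whenever $|\theta-p/q|<1/N(q)$. The lemma follows, since $|\theta-p_n/q_n|<1/A_{n+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
Write $a=a(\theta)$, $\alpha=\alpha(\theta)$ and $\cc=\cc(\theta)$. The orbit of $a$ accumulates at the Cremer point $\alpha$. So $a$ does not escape, and is not on a hair. Nor does its orbit converge to an attracting or parabolic cycle, so $a\in J(E_\theta)$ by \cite[Proposition~2.1]{ER18}.

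Suppose that $a$ is an endpoint, that is, the landing point of a ray with some address $\rr\in\Z^{\N_0}$. (This is equivalent to the definition of endpoints by arcs in \cite{AR17,ER18}; see \cite[Corollary~4.3]{FRS08}.) The preimages of this ray are the rays with addresses $k\rr$, for $k\in\Z$. Along each of them, the real part tends to $+\infty$ in one direction and to $-\infty$ in the other. So they divide the plane into strips.

One of these strips contains $\alpha$, and hence all rays that land at $\alpha$. The addresses of these rays therefore lie between $k\rr$ and $(k+1)\rr$, for some $k$. By Theorem~\ref{thm:main}, they include $\s(\theta,x)$ for a dense set of $x$. Letting $x\searrow0$ and $x\nearrow1$, we obtain
\[ k\rr\leq0\cc<1\cc\leq(k+1)\rr. \]
Thus $k=0$ and $\rr=\cc$. But by Lemma~\ref{lem:accumulation}, the ray with address $\cc$ accumulates at $\alpha\neq a$. So it does not land at $a$, which is a contradiction.
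\end{proof}

\section{Quadratic polynomials}\label{sec:quad}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
The proof of Theorem~\ref{thm:main} applies word for word to $P_\theta$, and gives the first statement. It remains to consider the components of $J\setminus\{0\}$, where $J=J(P_\theta)$.

Let $\mathcal L\subset\R/\Z$ be the set of $x\notin\Z\theta+\Z$ for which $R^\theta_x$ lands at $0$. This set is dense, and $\mathcal L+\theta\subset\mathcal L$. For distinct $x,y\in\mathcal L$, let $S(x,y)$ be the open sector with vertex $0$ that extends anticlockwise from $R^\theta_x$ to $R^\theta_y$. Let $z\in J\setminus\{0\}$. The closed arcs $[x,y]$ for which $z\in S(x,y)$ have the finite intersection property, and include arbitrarily short arcs. So they have exactly one common point, which we call $\tau(z)$. The function
\[ \tau\colon J\setminus\{0\}\to\R/\Z \]
is continuous, because sectors are open. Two points with different values of $\tau$ are separated by the boundary of a sector, and hence lie in different components of $J\setminus\{0\}$. It therefore suffices to show that $\tau$ takes uncountably many values.

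Suppose that $x,y\in\mathcal L$ and $0<x<y<1$. The angles of $R^\theta_x$ and $R^\theta_y$ lie strictly between $0\cc(\theta)$ and $1\cc(\theta)$, so they differ by less than $1/2$. The involution $z\mapsto-e^{2\pi i\theta}-z$, which exchanges the two preimages of each point, moves $0$ and adds $1/2$ to external angles. So the closure of $S(x,y)$ is disjoint from its image under this involution. It follows that $P_\theta$ maps $S(x,y)$ homeomorphically onto $S(x+\theta,y+\theta)$, and that the latter sector does not contain the critical value.

Let $c_n\in J$ be the $n$-th iterate of the critical point, and note that $c_1\neq0$. By the preceding paragraph, $\tau(c_1)=\theta$, and inductively $c_n\neq0$ and $\tau(c_n)=n\theta$ for all $n\geq1$. In particular, the values $\tau(c_n)$ are pairwise distinct.

Since $P_\theta$ has a Cremer point, its critical point is recurrent by Ma\~n\'e's theorem \cite{Man93}. Set $r=|c_1|/2$. Then the non-empty set $\{\tau(c_n)\colon n\geq1,\ |c_n|>r\}$ has no isolated points, and so its closure is uncountable. This closure is contained in the compact set $\tau(\{z\in J\colon|z|\geq r\})$, which completes the proof.
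\end{proof}

\end{document}
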